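\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=false]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mc}{\mathcal}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title[From Barenblatt to Griffith without global minimality]{From Barenblatt to Griffith without global minimality: planar cracks of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Griffith's criterion is derived from Barenblatt's cohesive theory for planar mode I cracks of arbitrary shape in a three-dimensional elastic body, with no use of global minimality. As the viscosity and the cohesive length vanish, solutions of a viscous cohesive model are shown to converge, for all load factors outside a countable set, to the least growing family of sets whose stress intensity factor never exceeds the critical value. This family exists for every load factor, obeys an energy inequality, and obeys the energy balance as long as it grows continuously. The argument is based on the superlevel sets of the history variable, which are controlled by barriers.
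\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Crack growth in elastic solids has two classical descriptions. According to Griffith \cite{Griffith}, a front advances only where the energy release rate reaches the toughness $\kappa$. According to Barenblatt \cite{Barenblatt} and Dugdale \cite{Dugdale}, the lips of the crack attract each other with a stress that decreases with the opening $u$. If this stress is $\frac\kappa\eps\sigma(\frac u\eps)$, with $\int\sigma=1$, the work of separation equals $\kappa$, while the zone where the forces act shrinks with $\eps$. The second theory is thus expected to reduce to the first as $\eps\to0$. Near a straight front this is confirmed by classical computations \cite{Barenblatt,Willis}.

For evolutions in more than one dimension, the limit has been justified when the state is a \emph{global} minimizer of the energy. This was done by Giacomini \cite{Giacomini} for time-discrete antiplane fracture, by Roub\'i\v cek, Scardia and Zanini \cite{RSZ} for adhesive contact, and by Riva \cite{Riva} for the debonding of membranes; see \cite{CF} for a recent account of globally stable cohesive evolutions. However, global minimality lets a crack cross energy barriers, and so it predicts growth in situations where Griffith's criterion does not. Evolutions ruled by local conditions have been constructed for cohesive cracks at fixed $\eps$, by vanishing viscosity \cite{Cagnetti,Almi,NegSca}, and for brittle cracks in two-dimensional bodies, where the front consists of points \cite{NegOrt,KMZ,LazToad}. The two theories have been compared, beyond global minimality, in one-dimensional models \cite{MarTru}. In a three-dimensional body the front is a curve, which is deformed by heterogeneities \cite{Rice,GaoRice} and may change its topology. To the best of our knowledge, for a general front neither the convergence of non-minimizing cohesive evolutions nor the existence of an evolution ruled by the local criterion was known.

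We address both questions for planar cracks under tensile loading. The opening $u$ is then a scalar function on the crack plane $\R^d$, with $d=2$ for a three-dimensional body, and the elastic response is given by $L=(-\Delta)^{1/2}$. A brittle crack is an open set $A$. Under an applied stress $f$, its opening solves $Lu=f$ in $A$ and vanishes elsewhere. Near a smooth front $u\approx K\sqrt{\dist(\cdot,A^c)}$, and Griffith's criterion for a growing crack $A(t)$ with normal velocity $V$ reads
\begin{equation}\label{eq:griffith}
V\ge0,\qquad \frac\pi8K^2\le\kappa,\qquad \Big(\frac\pi8K^2-\kappa\Big)V=0 .
\end{equation}
On the cohesive side we consider, for a load factor $\lambda>0$, the viscous problem
\begin{equation}\label{eq:viscintro}
\eta\,\partial_tu+Lu+\frac\kappa\eps\,\sigma\Big(\frac\gamma\eps\Big)\frac u\gamma=\lambda p,\qquad \gamma(t)=\max_{s\le t}u(s),
\end{equation}
where the cohesive term is absent on the initial crack $A_0$. The history variable $\gamma$ makes the process irreversible.

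Our result is the following. Among the growing families of open sets that contain $A_0$ and satisfy the second condition in \eqref{eq:griffith} in a weak sense, there is a least one, $A_\lambda(t)$. It fulfils an energy inequality at all times. It fulfils the energy balance, which is the integrated form of the third condition, on every interval where it grows continuously. For all $\lambda$ outside a countable set, it is the limit of the solutions of \eqref{eq:viscintro} as $\eps\to0$ and $\eta=o(\eps^2)$. The initial crack is any bounded Lipschitz set, the toughness may be heterogeneous, and the load need not be monotone or proportional. If the load is strictly increasing, no value of $\lambda$ is excluded.

Following \cite{Riva}, an approximate broken region is defined as a superlevel set of the history variable. There, as here, its monotonicity in time produces a limit set although no perimeter bound is available. This set is at first artificial and has to be tied to the limit displacement. Finally, only stability and one energy inequality are passed to the limit, the opposite inequality being a consequence of stability \cite{MagRivTol}. In \cite{Riva} these steps rest on the global minimality of the solutions, and three new points are needed to carry them out without it.

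First, competitors are replaced by barriers. For this reason we use a locally uniform lower limit of the sets, as is customary in front propagation \cite{BarSou}, in place of the weak$^*$ limit of their characteristic functions. The barriers are modelled on one-dimensional profiles, which we obtain by superposing Dugdale's solutions.

Second, an upper barrier must be built from a stable set with no regularity. The usual remedy is an inf-convolution \cite{CaffSalsa}, but this shrinks the set, which then no longer contains $A_0$. We restore the inclusion by a small diffeomorphism. If its size lies between the width $\eps^2$ of the cohesive zone and the critical opening $\eps$, the error it creates in the equation is negligible. In this way no star-shapedness is needed.

Third, local stability gives no direct control on the energy released by a finite increment of the crack. We obtain such a control by freezing the cohesive forces along the barriers. This leads to a convex problem, for which the chain rule is elementary.

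Least supersolutions are a classical tool for one-phase free boundary problems \cite{CaffSalsa}. Feldman, Kim and Po\v z\'ar \cite{FKP} used them to define rate-independent motions of droplets, which they characterized in the star-shaped case. Our notion of solution is a nonlocal and irreversible analogue of theirs. For the static singular limit we refer to \cite{BCN}, and to \cite{PSS} in the fractional case.

Section~\ref{sec:setting} introduces the two models and states the result, Theorem~\ref{thm:main}. Section~\ref{sec:proof} contains its proof. In Appendix~\ref{app} we show that the viscous problem has a solution.

\subsection*{Notations}
We write $B_\rho(c)$ for the open ball of centre $c$ and radius $\rho$, $B_\rho=B_\rho(0)$, $a^+=\max\{a,0\}$, and $\chi_A$ for the characteristic function of $A$. We set
\[
Lv(x)=c_d\,\mathrm{P.V.}\!\int_{\R^d}\frac{v(x)-v(x')}{|x-x'|^{d+1}}\d x',\qquad [v]^2=\langle Lv,v\rangle,
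\]
with $c_d$ such that the symbol of $L$ is $|\cdot|$. Inequalities involving $L$ are meant in the sense of distributions, unless $L$ is evaluated at a point. The space $H^{1/2}_0(A)$ is the closure of $C_c^\infty(A)$ in $H^{1/2}(\R^d)$, and $C_0(\R^d)$ consists of the continuous functions vanishing at infinity. The letters $C,c$ denote positive constants independent of $\eps$. A dot stands for a time derivative.

\section{Setting and main result}\label{sec:setting}

Let $d\ge1$. We consider an infinite, homogeneous and isotropic elastic body, with a crack lying in a plane identified with $\R^d$ and loaded symmetrically with respect to it. If $u$ is the opening, the normal stress on the plane equals the stress of the uncracked body minus a multiple of $Lu$, see \cite{Rice}. We choose units in which this multiple is $1$. The cases $d=2$ and $d=1$ correspond to three-dimensional elasticity and to plane strain.

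The initial crack $A_0$, the toughness $\kappa$ and the stress $p$ satisfy:
\begin{subequations}\label{eq:data}
\begin{gather}
A_0\subseteq\R^d\text{ is nonempty, open, bounded and Lipschitz};\\
\kappa\in C^2(\R^d),\qquad \inf\kappa>0,\qquad \|\kappa\|_{C^2(\R^d)}<+\infty;\\
p\text{ is Lipschitz on }[0,T]\times\R^d,\qquad 0<p(t,x)\le C(1+|x|)^{-d-1}.
\end{gather}
\end{subequations}
The applied stress is $\lambda p$, where $\lambda>0$ is the load factor.

\subsection{Brittle cracks}

For a bounded open set $A$ and a bounded function $f\ge0$, let $\hh_{A,f}$ be the minimizer of $\frac12[v]^2-\int fv$ in $H^{1/2}_0(A)$. We take the representative that is continuous in $A$ and zero outside $A$. The elastic energy of the crack $A$ at time $t$ is the corresponding minimum for $f=\lambda p(t)$, namely
\[
\mc E(t,A)=-\frac\lambda2\int_{\R^d}p(t)\,\hh_{A,\lambda p(t)}\d x .
\]
We call $(y,\nu)$, with $|\nu|=1$, a \emph{contact pair} of $A$ if $y\notin A$ and $B_\rho(y+\rho\nu)\subseteq A$ for some $\rho>0$. At a contact pair the stress intensity factor is
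\[
K(A,f;y,\nu):=\limsup_{s\downarrow0}\frac{\hh_{A,f}(y+s\nu)}{\sqrt s}\in[0,+\infty].
\]
Setting $k_*:=\sqrt{8/\pi}$, we say that $A$ is \emph{stable under $f$} if
\begin{equation}\label{eq:stable}
K(A,f;y,\nu)\le k_*\sqrt{\kappa(y)}\qquad\text{for every contact pair }(y,\nu)\text{ of }A .
\end{equation}
For a smooth set this is the second condition in \eqref{eq:griffith}.

\begin{defn}\label{def:griffith}
A map $(0,T]\ni t\mapsto A(t)$ is a \emph{$\lambda$-stable evolution} if:
\begin{itemize}[leftmargin=1.4cm]
\item[\textup{(CO)}] $A(t)$ is open and bounded for all $t$;
\item[\textup{(ID)}] $A_0\subseteq A(t)$ for all $t$;
\item[\textup{(IR)}] $A(s)\subseteq A(t)$ for all $s\le t$;
\item[\textup{(LS)}] $A(t)$ is stable under $\lambda p(t)$ for all $t$.
\end{itemize}
It is a \emph{Griffith evolution} if in addition:
\begin{itemize}[leftmargin=1.4cm]
\item[\textup{(EI)}] for all $0<s<t\le T$,
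\[
\mc E(t,A(t))+\int_{A(t)\setminus A(s)}\kappa\d x\le\mc E(s,A(s))-\lambda\int_s^t\!\!\int_{\R^d}\dot p(\tau)\,\hh_{A(\tau),\lambda p(\tau)}\d x\d\tau;
\]
\item[\textup{(EB)}] equality holds in \textup{(EI)} whenever $\tau\mapsto\dist(x,A(\tau)^c)$ is continuous on $[s,t]$ for every $x\in\R^d$.
\end{itemize}
\end{defn}

\begin{rmk}
If the front moves smoothly, the rate of energy release is $\frac\pi8\int_{\partial A(t)}K^2V$ by Irwin's formula \cite{Rice,DFW}. Then (EB) reads $\int_{\partial A(t)}(\frac\pi8K^2-\kappa)V=0$, and together with (IR) and (LS) it gives \eqref{eq:griffith}. The time $t=0$ is left out because $A_0$ need not be stable.
\end{rmk}

\subsection{Cohesive cracks}

The softening law $\sigma\colon[0,+\infty)\to[0,+\infty)$ satisfies:
\begin{enumerate}[label=($\sigma$\arabic*),leftmargin=1.4cm]
\item\label{s1} $\sigma$ is Lipschitz and nonincreasing;
\item\label{s2} $\sigma>0$ on $[0,1)$, $\sigma=0$ on $[1,+\infty)$, and $\int_0^1\sigma=1$.
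\end{enumerate}
We set $\psi(y)=\int_0^y\sigma$. Unloading is linear, as in the model example of \cite{Riva}, so the cohesive density is
\[
\Phi(y,z)=\psi(z)-\sigma(z)\frac{z^2-y^2}{2z}\quad\text{for }0\le y\le z,\ z>0,\qquad\Phi(0,0)=0 .
\]
Note that $\Phi$ is Lipschitz, that $0\le\Phi(y,z)\le\psi(z)\le1$, and that $\Phi(y,z)=1$ for $z\ge1$.

\begin{defn}\label{def:visc}
Given $\eps,\eta,\lambda>0$, a \emph{viscous cohesive evolution} is a nonnegative function
\[
u\in C([0,T];C_0(\R^d))\cap H^1(0,T;L^2(\R^d))\cap L^2(0,T;H^1(\R^d))
\]
such that, setting $\gamma(t,x)=\max_{s\le t}u(s,x)$, for some function $\xi$ one has:
\begin{itemize}[leftmargin=1.4cm]
\item[\textup{(ID)$^\eps$}] $u(0)=0$;
\item[\textup{(EQ)$^\eps$}] $\eta\dot u+Lu+\xi=\lambda p$ a.e. in $(0,T)\times\R^d$;
\item[\textup{(CL)$^\eps$}] $\xi=0$ in $A_0$, while outside $A_0$ there hold $0\le\xi\le\frac\kappa\eps\sigma(\frac\gamma\eps)$ and, where $\gamma>0$, $\xi=\frac\kappa\eps\sigma(\frac\gamma\eps)\frac u\gamma$.
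\end{itemize}
\end{defn}

Such evolutions exist, see Appendix~\ref{app}. We shall not need uniqueness.

\begin{prop}\label{prop:basic}
A viscous cohesive evolution satisfies $u\le C/\eta$. Moreover, the energy
\[
\mc F^\eps(t)=\frac12[u(t)]^2-\lambda\int_{\R^d}p(t)u(t)\d x+\int_{A_0^c}\kappa\,\Phi\Big(\frac{u(t)}\eps,\frac{\gamma(t)}\eps\Big)\d x
\]
fulfils, for all $0\le s<t\le T$,
\begin{equation}\label{eq:EBeps}
\mc F^\eps(t)+\eta\int_s^t\|\dot u\|_{L^2}^2\d\tau=\mc F^\eps(s)-\lambda\int_s^t\!\!\int_{\R^d}\dot p\,u\d x\d\tau .
\end{equation}
\end{prop}

\begin{proof}
Let $P_s$ be the Poisson kernel of the half-space. Since $\xi\ge0$, Duhamel's formula gives $u(t)\le\frac\lambda\eta\int_0^tP_{(t-s)/\eta}*p(s)\d s$. This proves the bound and shows that $\gamma(T)$ is integrable.

For a.e. $x\notin A_0$, the functions $u(\cdot,x)$ and $\gamma(\cdot,x)$ are absolutely continuous. On $\{u<\gamma\}$ the second one is locally constant. On $\{u=\gamma\}$ we have $\Phi(\frac u\eps,\frac\gamma\eps)=\psi(\frac u\eps)$, and $\dot u=0$ a.e. on $\{\gamma=0\}$. Hence $\kappa\,\partial_t\Phi(\frac u\eps,\frac\gamma\eps)=\xi\dot u$ a.e., and \eqref{eq:EBeps} follows by testing (EQ)$^\eps$ with $\dot u$.
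\end{proof}

\subsection{From cohesive to brittle}

From now on the viscosity $\eta=\eta_\eps>0$ satisfies
\begin{equation}\label{eq:eta}
\lim_{\eps\to0}\eta_\eps/\eps^2=0 .
\end{equation}
It may be arbitrarily small with respect to $\eps$. We denote by $u^\eps$ any viscous cohesive evolution, by $\gamma^\eps$ its history variable and by $\xi^\eps$ its cohesive force. Following \cite{Riva}, the \emph{$\eps$-crack} is
\begin{equation}\label{eq:Aeps}
A^\eps(t):=A_0\cup\{\gamma^\eps(t)\ge\eps\}.
\end{equation}
It is nondecreasing in $t$, and $\xi^\eps$ vanishes on it.

\begin{thm}\label{thm:main}
Assume \eqref{eq:data}, \ref{s1}, \ref{s2} and \eqref{eq:eta}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $\lambda>0$ there is a $\lambda$-stable evolution $A_\lambda$ which is contained, at each time, in every other one. It is a Griffith evolution.
\item Let $u^\eps$ be viscous cohesive evolutions with load factor $\lambda$, and let $t\in(0,T]$. Every compact subset of $A_\lambda(t)$ lies in $A^\eps(t)$ for small $\eps$, and $|A^\eps(t)\setminus A_\mu(t)|\to0$ for every $\mu>\lambda$.
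\item There is an at most countable set $\mc N\subseteq(0,+\infty)$, depending only on $A_0,\kappa,p$, with the following property. Let $\lambda\notin\mc N$ and $u(t):=\hh_{A_\lambda(t),\lambda p(t)}$. Then $u^\eps\to u$ strongly in $L^2(0,T;H^{1/2}(\R^d))$, and for all but countably many $t$,
\begin{gather*}
u^\eps(t)\to u(t)\text{ uniformly},\qquad\chi_{A^\eps(t)}\to\chi_{A_\lambda(t)}\text{ in }L^1(\R^d),\\
\int_{A_0^c}\kappa\,\Phi\Big(\frac{u^\eps(t)}\eps,\frac{\gamma^\eps(t)}\eps\Big)\d x\to\int_{A_\lambda(t)\setminus A_0}\kappa\d x .
\end{gather*}
If $p$ is strictly increasing in time, then $\mc N$ is empty.
\end{enumerate}
\end{thm}

The limit does not depend on the shape of $\sigma$, and no subsequence is extracted. Minimality prevents the premature growth allowed by global minimization. Indeed, if $A_\lambda(s)$ is stable under $\lambda p(\tau)$ for all $\tau\in[s,t]$, then freezing the crack on $[s,t]$ gives another $\lambda$-stable evolution, whence $A_\lambda(t)=A_\lambda(s)$. We point out that on intervals containing jumps we only prove the inequality (EI), and that the method depends on the maximum principle for $L$.

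\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Section~\ref{sec:prel} collects some estimates on stable sets and constructs the one-dimensional profiles. In Section~\ref{sec:barriers} we prove that the $\eps$-crack cannot leave a strictly stable set, and that it must cross an unstable front. These two facts are used in Section~\ref{sec:limit} to construct $A_\lambda$ as a limit of $\eps$-cracks. In Section~\ref{sec:asymptotic} we link this set to the limit opening and prove the energy conditions.

\subsection{Preliminaries on stable sets}\label{sec:prel}

We use the following standard facts, for which we refer to \cite{Landkof,Silvestre,RosSerra,Bucur}.

The function $\hh_{A,f}$ solves $L\hh_{A,f}=f$ in $A$. It is linear in $f$, nonnegative, and nondecreasing in $A$. It is continuous on $\R^d$ if $A$ is smooth, and $\hh_{A_n,f}\uparrow\hh_{A,f}$ if $A_n\uparrow A$. If $Lw=f$ in $B_1$, then
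\begin{equation}\label{eq:interior}
\|w\|_{C^{1,1/2}(B_{1/2})}\le C\Big(\|f\|_{C^{0,1}(B_1)}+\|w\|_{L^\infty(B_1)}+\int_{\R^d}\frac{|w|\d x}{(1+|x|)^{d+1}}\Big).
\end{equation}

The maximum principle states that a function $w$, continuous on the closure of a bounded open set $D$, with $Lw\le0$ in $D$ and $w\le0$ outside $D$, is nonpositive. The same holds for $\eta\partial_t+L$ in a cylinder if $w\le0$ at the initial time. We record three consequences, for bounded continuous functions $w$.
\begin{enumerate}[label=(M\arabic*),leftmargin=1.4cm]
\item\label{M1} If $w\ge0$ and $Lw\ge f$ in $A$, then $w\ge\hh_{A,f}$. If $w<0$ outside $A$ and $Lw\le f$ in $A$, then $w\le\hh_{A,f}$.
\item\label{M2} If $D\subseteq B_R$, $\eta\dot w+Lw\le0$ in $(s,t)\times D$ and $w\le0$ outside $D$, then $\sup w(t)\le e^{-c(t-s)/\eta}\sup w(s)^+$, with $c=c(d,R)$.
\item\label{M3} Let $\eta\ge0$, and let $\eta\dot w+Lw\le g$ near $(t_0,z)$ for $t\le t_0$, with $g$ continuous. Let $\varphi=\varphi(x)$ be bounded and of class $C^2$ near $z$. If $w(t)\le\varphi$ for $t\le t_0$ close to $t_0$, and $w(t_0,z)=\varphi(z)$, then $L\varphi(z)\le g(t_0,z)$.
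\end{enumerate}
For \ref{M1} one exhausts $A$ by smooth sets. For \ref{M2} one uses that $L\chi_{B_{2R}}\ge c$ in $B_R$. If \ref{M3} failed, $\varphi-w$ would be a nonnegative strict supersolution in a small cylinder, hence positive at $(t_0,z)$.

For a ball $\beta=B_\rho(x_0)\subseteq A$, Riesz's formula gives $\hh_{A,f}=\hh_{\beta,f}+\mc P_\beta[\hh_{A,f}]$ in $\beta$, where
\begin{equation}\label{eq:riesz}
\begin{gathered}
\mc P_\beta[g](x)=c_d'\int_{\beta^c}\Big(\frac{\rho^2-|x-x_0|^2}{|z-x_0|^2-\rho^2}\Big)^{1/2}\frac{g(z)\d z}{|x-z|^d},\\
0\le\hh_{\beta,f}(x)\le C\|f\|_\infty(\rho^2-|x-x_0|^2)^{1/2}.
\end{gathered}
\end{equation}
The Green function of $\beta$ is at most $C\dist(x,\beta^c)^{1/2}\dist(z,\beta^c)^{1/2}|x-z|^{-d}$. Finally, the Kelvin transform of the torsion function of $B_1$,
\[
\varphi_*(x)=|x|^{-d}\sqrt{(|x|^2-1)^+},
\]
satisfies $L\varphi_*=c|x|^{-d-1}$ for $|x|>1$.

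\begin{lemma}\label{lem:boundary}
Let $D\subseteq B_2\setminus\overline{B_1}$ be open, and let $w$ be continuous, with $Lw\le1$ in $D$, $w\le0$ in $B_2\setminus D$, $w\le1$ in $B_4$ and $\int_{B_4^c}w^+|x|^{-d-1}\d x\le1$. Then $w\le C\dist(\cdot,B_1)^{1/2}$ in $B_2$.
\end{lemma}

\begin{proof}
We have $L(w\chi_{B_4})\le C$ in $D$. Thus $w\chi_{B_4}\le C\varphi_*$ by the maximum principle.
\end{proof}

For a ball $\beta=B_\rho(x_0)$ and a point $y\in\partial\beta$ we set
\[
I_{\beta,y}[g]:=c_d'\sqrt{2\rho}\int_{\beta^c}\frac{g(z)\d z}{(|z-x_0|^2-\rho^2)^{1/2}|z-y|^d}.
\]

\begin{lemma}\label{lem:K}
Let $y\notin A$ and $\beta=B_\rho(y+\rho\nu)\subseteq A$. Write $\hh=\hh_{A,f}$ and $I=I_{\beta,y}[\hh]$. Then
\begin{equation}\label{eq:KI}
I\le K(A,f;y,\nu)\le I+C\sqrt\rho,\qquad\hh(y+\rho\nu)\le C(\rho+\sqrt\rho\,I),
\end{equation}
with $C$ depending on $d$ and $\|f\|_\infty$. If moreover $\hh\le C_0\dist(\cdot,B_{\rho/4}(y-\frac\rho4\nu))^{1/2}$, then
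\begin{equation}\label{eq:expansion}
\hh(y+x)\le I\sqrt{(x\cdot\nu)^+}+\big(C_0\,\omega(|x|/\rho)+C\sqrt\rho\big)|x|^{1/2},
\end{equation}
where $\omega$ depends only on $d$, and $\omega(s)\to0$ as $s\to0$.
\end{lemma}

\begin{proof}
Let $y=0$. For $z\notin\beta$ we have $|s\nu-z|^2\ge(1-s/\rho)|z|^2$. Hence $\mc P_\beta[\hh](s\nu)/\sqrt s\to I$ as $s\downarrow 0$, by this bound and Fatou's lemma. Since also $|z|\le2|z-\rho\nu|$, both claims in \eqref{eq:KI} follow from \eqref{eq:riesz}.

In \eqref{eq:expansion}, the term $C\sqrt\rho\,|x|^{1/2}$ accounts for $\hh_{\beta,f}$. For the other terms we may rescale to $\rho=C_0=1$. Fix $\alpha\in(0,1)$. If $x\cdot\nu<\alpha|x|$, the assumption gives $\hh(x)\le C(\alpha+|x|)^{1/2}|x|^{1/2}$. Suppose now that $x\cdot\nu\ge\alpha|x|$ and $0<|x|<\alpha$. Then $x\in\beta$, and $|x-z|\ge\alpha|z|/3$ for all $z\notin\beta$.

Let $m$ be the measure with density $\hh(z)(|z-\nu|^2-1)^{-1/2}$ on $\beta^c$. In a small ball $B_s$, it is carried by the cusp between two tangent balls. There $\hh\le Cs$, and the sections in the direction $\nu$ have length at most $Cs^2$. Therefore $m(B_s)\le Cs^{d+1}$ and $\int_{B_s}|z|^{-d}\d m\le Cs$. Since $\hh\le C|z|^{1/2}$, we also have $\int|z|^{-d}\d m\le C$. Splitting the integral at $s=|x|^{1/2}$, we get for small $|x|$
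\[
\int|x-z|^{-d}\d m\le C\alpha^{-d}s+(1-s)^{-d}\int|z|^{-d}\d m .
\]
As $1-|x-\nu|^2\le2x\cdot\nu$, it follows that $\mc P_\beta[\hh](x)\le(I+C\alpha^{-d}|x|^{1/2})\sqrt{x\cdot\nu}$. We conclude by letting $|x|\to0$ and then $\alpha\to0$.
\end{proof}

\begin{lemma}\label{lem:stable}
If $A\subseteq B_R$ is stable under a Lipschitz function $f\ge0$, then
\begin{equation}\label{eq:holder}
\hh_{A,f}\le C\dist(\cdot,A^c)^{1/2},\qquad\|\hh_{A,f}\|_{C^{0,1/2}(\R^d)}\le C,
\end{equation}
with $C$ depending only on $d$, $R$, $\sup\kappa$ and $\|f\|_{C^{0,1}}$. Moreover, for every $\lambda>0$ and all large $R$, the constant map $B_R$ is a $\lambda$-stable evolution.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:KI} and \eqref{eq:stable}, applied to the largest ball in $A$ with a given centre. The second one follows from the first and from \eqref{eq:interior}, rescaled on the same ball.

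For the last claim, split $p(t)$ into its restrictions to $B_{R/2}$ and to the complement. By the bound on the Green function, the first part contributes at most $C\lambda R^{1/2-d}$ to the stress intensity factor of $B_R$. By \eqref{eq:riesz}, the second part contributes at most $C\lambda R^{-d-1/2}$.
\end{proof}

We now turn to the profiles. They are functions of one variable $Y$. If $W$ is such a function, then $L$ applied to $x\mapsto W(x\cdot\nu)$ gives $(LW)(x\cdot\nu)$. Recall also that $L\sqrt{Y^+}=0$ for $Y>0$.

\begin{lemma}\label{lem:profile}
Let $\sigma_*=\sum_{j=1}^nc_j\chi_{[0,y_j)}$, with $c_j,y_j>0$. There is a uniformly continuous function $W$, null on $(-\infty,0]$ and strictly increasing on $[0,+\infty)$, such that
\[
LW\ge-\sigma_*(W)\ \text{ in }\R,\qquad LW=-\sigma_*(W)\ \text{ in }(0,+\infty),
\]
and such that $W(Y)-k_W\sqrt{Y^+}$ is bounded, where $k_W=k_*\big(\int\sigma_*\big)^{1/2}$.
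\end{lemma}

\begin{proof}
For $a>0$, Dugdale's profile is given by $W_a(Y)=0$ for $Y\le0$ and by
\[
W_a(Y)=\frac1\pi\int_0^Y\log\Big|\frac{\sqrt s+\sqrt a}{\sqrt s-\sqrt a}\Big|\d s=\frac1\pi\Big(2\sqrt{aY}-(a-Y)\log\Big|\frac{\sqrt Y+\sqrt a}{\sqrt Y-\sqrt a}\Big|\Big)
\]
for $Y>0$. The function $\frac1\pi\log\frac{\sqrt z+\sqrt a}{\sqrt z-\sqrt a}$ is holomorphic in the upper half-plane and vanishes at infinity. On the real axis its real part is $W_a'$, so its imaginary part is $LW_a$. Thus $LW_a=0$ on $(a,+\infty)$, $LW_a=-1$ on $(0,a)$, and $-1<LW_a<0$ on $(-\infty,0)$. The explicit formula shows that $W_a(Y)-\frac4\pi\sqrt{aY^+}$ is bounded and that
\begin{equation}\label{eq:recip}
W_a(b)+W_b(a)=\frac4\pi\sqrt{ab}\qquad\text{for all }a,b>0 .
\end{equation}

We look for $W=\sum_jc_jW_{a_j}$ such that $W(a_i)=y_i$ for every $i$. Let $(a_1,\dots,a_n)$ vary in a cube $[\underline a,\overline a]^n$. If $a_i=\overline a$, then $W(a_i)\ge\frac2\pi c_i\overline a$, which exceeds $y_i$ when $\overline a$ is large. If $a_i=\underline a$, then $W(a_i)\le\frac4\pi\sqrt{\underline a\,\overline a}\sum_jc_j$ by \eqref{eq:recip}, which is less than $y_i$ when $\underline a$ is small. The Poincar\'e--Miranda theorem provides a solution.

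Since $W$ is increasing, $\sigma_*(W)=\sum_jc_j\chi_{\{Y<a_j\}}$, and the claims on $LW$ follow. Finally, $k_W=\frac4\pi\sum_jc_j\sqrt{a_j}$, and by \eqref{eq:recip}
\[
\int\sigma_*=\sum_ic_iy_i=\sum_{i,j}c_ic_jW_{a_j}(a_i)=\frac2\pi\Big(\sum_jc_j\sqrt{a_j}\Big)^2=\frac\pi8k_W^2 .\qedhere
\]
\end{proof}

\subsection{Barriers}\label{sec:barriers}

We begin with the construction of the upper barrier. Fix $\theta\in(0,1)$, and let $\delta\in(0,\frac12)$ be so small that $\int_{2\delta}^1\sigma>\theta^2$. Choose a step function $\sigma_*\le\sigma(\cdot+2\delta)$ as in Lemma~\ref{lem:profile}, with $\int\sigma_*>\theta^2$, and let $W$ be its profile. Let $h>0$ be such that $W(Y)-W(Y-h)\le\delta$ for all $Y$. We define $\widetilde W$ as $\delta$ plus the convolution of $W$ with a mollifier supported in $[0,h]$. Then $\widetilde W$ is smooth and nondecreasing, it equals $\delta$ on $(-\infty,0]$, and
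\begin{equation}\label{eq:Wtilde}
L\widetilde W(Y)\ge-\sigma_*(W(Y-h))\ge-\sigma_*\big((\widetilde W(Y)-2\delta)^+\big)\ge-\sigma(\widetilde W(Y)).
\end{equation}
Let $\bar\kappa=\sup\kappa$. Since $k_W>\theta k_*$, there is $M>0$ such that
\begin{equation}\label{eq:M}
\widetilde W(Y)\ge m(Y)+1\quad\text{for }Y\ge M-\bar\kappa,\qquad\text{where }m(Y):=2+\theta k_*\sqrt{(Y+\bar\kappa)^+}.
\end{equation}
We set $\widehat W(Y):=\widetilde W(Y)+((Y-M)^+)^3$.

Since $A_0$ is Lipschitz, it admits a smooth transversal vector field (see e.g.\ \cite{HMT}). Thus there is $X\in C_c^\infty(\R^d;\R^d)$ such that $B_{2r}(x+rX(x))\subseteq A_0$ for all $x\in\overline{A_0}$ and all small $r>0$. We choose
\[
r:=\eps^{3/2},\qquad\Xi(x):=x+rX(x),
\]
so that $\eps^2\ll r\ll\eps$ and $\Xi$ is a diffeomorphism for small $\eps$. Note that $\chi_{\Xi^{-1}(B)}\to\chi_B$ in $L^1(\R^d)$ for every bounded measurable set $B$.

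Given $R,Q>0$, we call $(B,q)$ an \emph{admissible pair} if $B$ is open, $A_0\subseteq B\subseteq B_R$, $q\ge0$, $\|q\|_{C^{0,1}}\le Q$, $q\ge1/Q$ on $B_{R+1}$, and $B$ is stable under $q$. To such a pair we associate
\begin{equation}\label{eq:barrier}
\begin{gathered}
F:=\dist(\Xi(\cdot),B^c)-r,\qquad E:=\{F>0\},\\
\Gamma:=\eps\widehat W\Big(\frac{\kappa F}{\eps^2}\Big),\qquad\Theta:=\min\{\Gamma,\,2\eps+\theta\hh_{E,q}\}.
\end{gathered}
\end{equation}
For small $\eps$, the function $F$ is $2$-Lipschitz, $F\ge r$ on $\overline{A_0}$, and $E\subseteq\Xi^{-1}(B)\subseteq B_{R+1}$. Moreover $\Gamma=\eps\delta$ outside $E$, and $\Gamma$ is nondecreasing with respect to $B$. In the next two lemmas, the constants and the smallness of $\eps$ are uniform over admissible pairs.

\begin{lemma}\label{lem:deform}
For small $\eps$ one has
\begin{equation}\label{eq:hE}
\hh_{E,q}\le(1+C\sqrt\eps)\,\hh_{B,q}\circ\Xi,\qquad\hh_{E,q}\le C(F^++\eps^2)^{1/2}.
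\end{equation}
Furthermore, let $\eps\to0$ along a sequence, and let the admissible pair and the point $z$ depend on $\eps$. Let $y$ be a point of $B^c$ nearest to $\Xi(z)$, and let $\nu$ be the direction of $\Xi(z)-y$. If $F(z)/\eps^2\to s_0\in\R$, $\kappa(z)\to\kappa_0$ and $\nu\to\nu_0$, then
\begin{equation}\label{eq:blowup}
\limsup_{\eps\to0}\frac1\eps\hh_{E,q}(z+\eps^2\zeta)\le k_*\sqrt{\kappa_0(s_0+1+\zeta\cdot\nu_0)^+}\qquad\text{for all }\zeta\in\R^d .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $G\subseteq B$ be open, and let $S=\Xi-e$ with $e\in\R^d$, $|e|\le r$. We claim that if
\begin{equation}\label{eq:hypG}
\hh_{G,q}\le C\dist(\cdot,G^c)^{1/2}\quad\text{in }\R^d,\qquad\dist(S(x),G^c)\ge\eps^2\quad\text{for }x\in E,
\end{equation}
then
\begin{equation}\label{eq:claim}
\hh_{E,q}\le(1+C\sqrt\eps)\,\hh_{G,q}\circ S .
\end{equation}

Set $w=\hh_{G,q}$, fix $x\in E$, and let $a=S(x)$ and $\ell=\dist(a,G^c)\in[\eps^2,R]$. By \eqref{eq:hypG} and \eqref{eq:interior} we have $|\nabla w(a)|\le C\ell^{-1/2}$ and
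\[
\begin{aligned}
|w(a+h)-w(a)-\nabla w(a)\cdot h|&\le C\ell^{-1}|h|^{3/2}&&\text{for }|h|\le\ell/2,\\
|w(a+h)-w(a)|&\le C|h|^{1/2}&&\text{for }|h|\ge\ell/2 .
\end{aligned}
\]
A change of variables yields
\[
L(w\circ S)(x)=c_d\,\mathrm{P.V.}\!\int\frac{w(a)-w(a+h)}{|h|^{d+1}}J(h)\d h,\qquad J(h)=\frac{|h|^{d+1}\det\nabla S^{-1}(a+h)}{|S^{-1}(a+h)-x|^{d+1}} .
\]
The principal value is unaffected, since $S(B_s(x))$ is symmetric about $a$ up to an error of order $s^2$. As $S^{-1}$ differs from the identity by $O(r)$ in $C^2$, we have $|J-1|\le Cr$ and $|J(h)-J(-h)|\le Cr|h|$. We use the second bound for the linear term on $\{|h|\le\ell/2\}$ and the first bound for the remaining terms. This gives
\[
|L(w\circ S)(x)-Lw(a)|\le Cr(\ell^{-1/2}+\ell^{1/2})\le Cr/\eps=C\sqrt\eps .
\]
Since $Lw(a)=q(a)\ge q(x)-Cr$ and $q(x)\ge1/Q$, we obtain $L(w\circ S)\ge(1-C\sqrt\eps)q$ in $E$. Now \eqref{eq:claim} follows from \ref{M1}.

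\emph{Step 2.} By \eqref{eq:holder}, condition \eqref{eq:hypG} holds for $G=B$ and any $|e|\le r-\eps^2$. The choice $e=0$ gives the first bound in \eqref{eq:hE}. For the second one, let $z\in E$, define $y$ and $\nu$ as in the statement, and take $e=(r-\eps^2)\nu$. Then $|S(z)-y|=F(z)+\eps^2$, and we conclude by \eqref{eq:claim} and \eqref{eq:holder}.

\emph{Step 3.} We prove \eqref{eq:blowup}. For small $\eps$, the number $\rho:=r+F(z)$ lies in $[r/2,2r]$, and $\beta:=B_\rho(y+\rho\nu)\subseteq B$. We take $e=(r-\eps^2)\nu$ and
\[
\beta':=B_{r/2}\big(y-\tfrac r2\nu\big),\qquad G:=B\setminus\overline{\beta'}\supseteq\beta .
\]
If $x\in E$, then $|\Xi(x)-y|>r$, so $S(x)$ lies outside $B_r(y-e)$. Since $\beta'\subseteq B_{r-\eps^2}(y-e)$, the second condition in \eqref{eq:hypG} holds.

Next, $\hh_{G,q}\le\hh_{B,q}\le C|\cdot-y|^{1/2}$ by \eqref{eq:holder}. We apply Lemma~\ref{lem:boundary} to $cr^{-1/2}\hh_{G',q}$, for smooth $G'\Subset G$, after mapping $\beta'$ onto $B_1$. Letting $G'\uparrow G$, we get $\hh_{G,q}\le C\dist(\cdot,\beta')^{1/2}$. Together with \eqref{eq:holder}, this gives the first condition in \eqref{eq:hypG}. It also allows us to apply \eqref{eq:expansion} to $G$, with
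\[
I=I_{\beta,y}[\hh_{G,q}]\le I_{\beta,y}[\hh_{B,q}]\le K(B,q;y,\nu)\le k_*\sqrt{\kappa(y)} .
\]
Finally, $S(z+\eps^2\zeta)-y=\eps^2((s_0+1)\nu_0+\zeta+o(1))$, while $\kappa(y)\to\kappa_0$, $\rho\to0$ and $\eps^2/\rho\to0$. So \eqref{eq:blowup} follows from \eqref{eq:claim} and \eqref{eq:expansion}.
\end{proof}

The following lemma says that, wherever $\Theta$ equals $\Gamma$, the cohesive force strictly exceeds the elastic one.

\begin{lemma}\label{lem:static}
There is $c>0$ such that the following holds for small $\eps$. If $\Theta(z)=\Gamma(z)$, then $z\notin\overline{A_0}$, and there is a bounded function $\varphi\ge\Theta$, of class $C^2$ near $z$, with $\varphi(z)=\Gamma(z)$ and
\begin{equation}\label{eq:strict}
L\varphi(z)+\frac{\kappa(z)}\eps\sigma\Big(\frac{\Gamma(z)}\eps\Big)\ge\frac c\eps .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:hE} and the cubic growth of $\widehat W$, the equality $\Theta(z)=\Gamma(z)$ forces $F(z)\le C\eps^2<r$. Hence $z\notin\overline{A_0}$, and again by \eqref{eq:hE},
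\begin{equation}\label{eq:growth}
\Theta(x)\le C(\eps^2+|x-z|)^{1/2}\qquad\text{for all }x\in\R^d .
\end{equation}

Suppose first that $F(z)\le-N\eps^2$, with $N\ge1$. Then $\Theta=\eps\delta$ in $B_{N\eps^2/2}(z)$, and we take $\varphi=\Theta$. By \eqref{eq:growth}, $\eps L\varphi(z)\ge-C/\sqrt N$. As $\sigma(\delta)>0$, we can fix $N$ so large that \eqref{eq:strict} holds in this case.

Suppose now that $F(z)>-N\eps^2$. Let $y$ and $\nu$ be as in Lemma~\ref{lem:deform}. The function $F_z(x):=|\Xi(x)-y|-r$ satisfies $F_z\ge F$ and $F_z(z)=F(z)$. We take
\[
\varphi=\eps\widehat W(\kappa F_z/\eps^2)\ \text{ in }B_{\eps^2}(z),\qquad\varphi=\Theta\ \text{ elsewhere}.
\]
It suffices to prove that $\eps$ times the left-hand side of \eqref{eq:strict} has a positive lower limit along any sequence $\eps\to0$ of such pairs and points. Passing to a subsequence, we may assume the convergences required in Lemma~\ref{lem:deform}. Set
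\[
\varphi_\eps(\zeta)=\varphi(z+\eps^2\zeta)/\eps,\qquad Y(\zeta)=\kappa_0(s_0+\zeta\cdot\nu_0),\qquad Y_0=Y(0).
\]
Since $\eps^2/r\to0$, the functions $\eps^{-2}(\kappa F_z)(z+\eps^2\zeta)$ converge to $Y(\zeta)$ in $C^2_{\rm loc}(\R^d)$. Together with \eqref{eq:blowup}, this gives
\[
\limsup_{\eps\to0}\Theta(z+\eps^2\zeta)/\eps\le\min\{\widehat W,m\}(Y(\zeta)).
\]
At $\zeta=0$ we deduce that $\widehat W(Y_0)\le m(Y_0)$, so $Y_0<M-\bar\kappa$ by \eqref{eq:M}. Therefore $\varphi_\eps\to\widetilde W\circ Y$ in $C^2(B_1)$. Outside $B_1$, by \eqref{eq:M} again,
\[
\limsup_{\eps\to0}\varphi_\eps\le\widetilde W\circ Y-\chi_{\{Y\ge M\}} .
\]
Thanks to \eqref{eq:growth} we can apply Fatou's lemma, and we obtain
\[
\liminf_{\eps\to0}\eps L\varphi(z)=\liminf_{\eps\to0}L\varphi_\eps(0)\ge\kappa_0L\widetilde W(Y_0)+c_d\int_{\{Y\ge M\}}\frac{\d\zeta}{|\zeta|^{d+1}} .
\]
By \eqref{eq:Wtilde}, the right-hand side is strictly larger than $-\kappa_0\sigma(\widetilde W(Y_0))$. This last number is the limit of $-\kappa(z)\sigma(\Gamma(z)/\eps)$, and the proof is complete.
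\end{proof}

We can now confine the $\eps$-crack.

\begin{prop}\label{prop:upper}
Let $u^\eps$ have load factor $\lambda$, and let $B(\cdot)$ be a $\mu$-stable evolution with $\mu>\lambda$. For every $t\in(0,T]$ and $\delta\in(0,1)$, if $\eps$ is small then
\begin{equation}\label{eq:upper}
\gamma^\eps(t)\le\eps\delta\ \text{ outside }\Xi^{-1}(B(t)),\qquad A^\eps(t)\subseteq\Xi^{-1}(B(t)).
\end{equation}
Moreover $u^\eps(t)\le\hh_{B(t),\mu p(t)}+o(1)$, uniformly in $\R^d$. Finally, for small $\eps$ the functions $u^\eps$ are uniformly bounded on $[0,T]\times\R^d$ and vanish outside a fixed ball.
\end{prop}

\begin{proof}
Fix $\theta\in(\lambda/\mu,1)$ and $R$ with $B(T)\subseteq B_R$. We may assume that $\delta$ is as small as required above. Let $t_i=it/n$, with $n$ so large that
\[
\lambda p(s)\le\theta q_i\ \text{ on }B_{R+1}\quad\text{whenever }|s-t_i|\le2t/n,\qquad\text{where }q_i:=\mu p(t_i).
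\]
For $i=1,\dots,n$ the pairs $(B(t_i),q_i)$ are admissible for a suitable $Q$. Let $E_i,\Gamma_i,\Theta_i$ be given by \eqref{eq:barrier}. We prove by induction that $\gamma^\eps(t_i)<\Gamma_i$ in $\R^d$.

We know that $\gamma^\eps(t_{i-1})<\Gamma_i$, because $\gamma^\eps(0)=0$ and $\Gamma_{i-1}\le\Gamma_i$. Let $s^*\in(t_{i-1},t_i]$ be any time with $\gamma^\eps(s^*)\le\Gamma_i$. Up to this time $u^\eps\le\eps\delta$ outside $E_i$. Hence there is a smooth set $D\Subset E_i$ outside which $u^\eps<\eps$ up to time $s^*$. We apply \ref{M2} to $u^\eps-\eps-\theta\hh_{D,q_i}$, starting from time $t_{i-2}$, or from time $0$ if $i=1$. In the latter case the initial value is negative. In the former it is at most $C/\eta$, and $\frac C\eta e^{-ct/(n\eta)}\le\eps$ for small $\eps$. In both cases $u^\eps\le2\eps+\theta\hh_{E_i,q_i}$ on $[t_{i-1},s^*]$, that is,
\begin{equation}\label{eq:uTheta}
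u^\eps(s)\le\Theta_i\qquad\text{for }s\in[t_{i-1},s^*].
\end{equation}

Assume that the claim fails. Since $u^\eps$ vanishes at infinity and $\Gamma_i\ge\eps\delta$, there is a first time $s^*$ at which $\gamma^\eps(s^*,z)=\Gamma_i(z)$ for some $z$. Then $u^\eps(s^*,z)=\Gamma_i(z)$, and $\Theta_i(z)=\Gamma_i(z)$ by \eqref{eq:uTheta}. Let $\varphi$ be given by Lemma~\ref{lem:static}. Since $z\notin\overline{A_0}$ and $\Gamma_i(z)>0$, by (CL)$^\eps$ the force $\xi^\eps$ is continuous near $(s^*,z)$, with value $\frac{\kappa(z)}\eps\sigma(\Gamma_i(z)/\eps)$ at that point. So \ref{M3} and \eqref{eq:strict} give $c/\eps\le\lambda\|p\|_\infty$, which is false for small $\eps$.

The claim for $i=n$ yields \eqref{eq:upper}. The bound on $u^\eps(t)$ follows from \eqref{eq:uTheta}, \eqref{eq:hE} and \eqref{eq:holder}.

For the last statement we take $t=T$, $\mu=\lambda+1$ and $B(\cdot)\equiv B_R$ with $R$ large, as allowed by Lemma~\ref{lem:stable}. Then \eqref{eq:uTheta} gives $u^\eps\le C$, and $\gamma^\eps\le\eps\delta$ outside $B_{R+1}$. Let $\phi\in C_c^\infty(B_{R+3};[0,1])$ be equal to $1$ on $B_{R+2}$, and let $\delta'\in(0,\delta)$. Define $\varphi=\eps\delta\phi+\eps\delta'$ outside $B_{R+1}$ and $\varphi=1+\sup u^\eps$ in $B_{R+1}$. A first contact of $\gamma^\eps$ with $\varphi$ can only occur at a point $z$ with $|z|\ge R+2$. There $L\varphi(z)\ge-C$ and $\xi^\eps\ge c\,\sigma(2\delta)/\eps$. This contradicts \ref{M3} if $\eps$ is small, independently of $\delta'$. Letting $\delta'\to0$, we get $u^\eps=0$ outside $B_{R+3}$.
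\end{proof}

The second barrier shows that an unstable front is crossed in an arbitrarily short time.

\begin{prop}\label{prop:lower}
Let $t_0\in(0,T]$, and let $(y,\nu)$ be a contact pair of a bounded open set $B$ such that $K(B,\lambda p(t_0);y,\nu)>k_*\sqrt{\kappa(y)}$. Then there are a compact set $H\subseteq B$ and $\tau>0$ with the following property. Let $u^\eps$ have a load factor $\mu$ with $|\mu-\lambda|<\tau$, and let $t_0-\tau<s<t\le t_0$. If $H\subseteq A^\eps(s)$ for all small $\eps$, then $B_\tau(y)\subseteq A^\eps(t)$ for all small $\eps$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of $H$ and $\tau$.} By \eqref{eq:KI} there is a small ball $\beta=B_\rho(x_0)$, tangent at $y$, with $\overline\beta\setminus\{y\}\subseteq B$ and $I_{\beta,y}[\hh_{B,\lambda p(t_0)}]>k_*\sqrt{\kappa(y)}$. Choose $\kappa_0>\kappa(y)$, a step function $\sigma_*=\sum_jc_j\chi_{[0,y_j)}\ge\sigma$ with $\max_jy_j=1$, and a number $k$, in such a way that
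\[
I_{\beta,y}[\hh_{B,\lambda p(t_0)}]>k\sqrt{\kappa_0},\qquad k>k_W .
\]
Here $W$ is the profile of $\sigma_*$. We write $a_j=W^{-1}(y_j)$ and $\bar a=\max_ja_j$.

By monotone convergence there are a smooth open set $D\Subset B$, a number $\theta<1$ and a function $g\in C_c(\R^d\setminus\overline\beta)$ such that $0\le g\le\theta\hh_{D,\lambda p(t_0)}$ and $I_{\beta,y}[g]>k\sqrt{\kappa_0}$. By the explicit form of the kernel in \eqref{eq:riesz}, we can find $\delta_0,\tau_0>0$ such that $\kappa\le\kappa_0$ in $B_{2\delta_0}(y)$, $g=0$ in $B_{\rho+2\tau_0}(x_0)$, and
\begin{equation}\label{eq:Pg}
\mc P_{B_\varrho(x_0)}[g](x)\ge k\sqrt{\kappa_0(\varrho-|x-x_0|)}\quad\text{if }|\varrho-\rho|\le2\tau_0,\ x\in B_\varrho(x_0)\cap B_{2\delta_0}(y).
\end{equation}
Decreasing $\tau_0$, we may assume that the compact set
\[
H:=\overline D\cup\overline{B_{\rho-\tau_0}(x_0)}\cup\big(\overline{B_{\rho+2\tau_0}(x_0)}\setminus B_{\delta_0}(y)\big)
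\]
is contained in $B$. We fix $\tau<\tau_0/2$ such that $\mu p(t')\ge\sqrt\theta\,\lambda p(t_0)$ on $D$ whenever $|\mu-\lambda|<\tau$ and $|t'-t_0|<\tau$.

\emph{Step 2: the induction.} For $\varrho>0$ let $Y_\varrho(x)=\kappa_0(\varrho-|x-x_0|)/\eps^2$. We say that $\mathrm P(\varrho,t')$ holds if
\[
\{Y_\varrho\ge a_j\}\subseteq A_0\cup\{\gamma^\eps(t')\ge\eps y_j\}\qquad\text{for every }j .
\]
Since $H\subseteq A^\eps(s)$, the property $\mathrm P(\rho-\tau_0,s)$ holds. Set $h=\eps\sqrt\eta$, so that $h/\eps^2\to0$ and $\eta/h\to0$ by \eqref{eq:eta}. We shall find $b>0$ such that, for small $\eps$,
\begin{equation}\label{eq:step}
\mathrm P(\varrho,t')\ \Longrightarrow\ \mathrm P(\varrho+b\eps^2/\kappa_0,\,t'+h)\qquad\text{if }|\varrho-\rho|\le\tau_0,\ s\le t'\le t-h .
\end{equation}
After at most $C/\eps^2$ steps, which take a time $o(1)$, we reach $\mathrm P(\rho+\tau_0,t)$. For the index with $y_j=1$, this gives $B_\tau(y)\subseteq A^\eps(t)$.

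\emph{Step 3: proof of \eqref{eq:step}.} Let $\bar u$ be the average of $u^\eps$ over $[t',t'+h]$. By Proposition~\ref{prop:upper}, the average of $\eta\dot u^\eps$ is $O(\eta/h)$, which is negligible with respect to the load on bounded sets. Since $\xi^\eps=0$ in $D$, we get $L\bar u\ge\theta\lambda p(t_0)$ in $D$. Hence $\bar u\ge g$ by \ref{M1}. Moreover, (CL)$^\eps$, the inequality $\sigma\le\sigma_*$ and $\mathrm P(\varrho,t')$ give
\[
L\bar u\ge-\frac\kappa\eps\sum_jc_j\chi_{\{Y_\varrho<a_j\}}\qquad\text{in }B_{\rho+2\tau_0}(x_0)\cup B_{2\delta_0}(y).
\]
In particular $L\bar u\ge0$ in the ball $\{Y_\varrho>\bar a\}$. By the maximum principle and \eqref{eq:Pg}, it follows that $\bar u\ge\eps k\sqrt{(Y_\varrho-\bar a)^+}$ in $B_{2\delta_0}(y)$.

Let $V(Y)=W(Y)+(k-k_W)\sqrt{Y^+}$. Then $V(a_j)>y_j$, so we can fix $b\in(0,\frac12\min_ja_j)$ such that $V(a_j-2b)>y_j$ for all $j$. To prove \eqref{eq:step}, it suffices to show that $\bar u(x)\ge\eps y_j$ whenever $x\in B_{\delta_0}(y)$ and $Y_\varrho(x)\in[a_j-b,a_j]$. Indeed $\gamma^\eps(t'+h)\ge\bar u$, and the points of this annulus that are outside $B_{\delta_0}(y)$ belong to $H$.

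Given such a point $x$, let $y'$ be its radial projection on $\partial B_\varrho(x_0)$ and let $\nu'$ be the inner normal at $y'$. Set
\[
v(\zeta)=\frac1\eps\bar u\Big(y'+\frac{\eps^2}{\kappa_0}\zeta\Big),\qquad w(\zeta)=V(\zeta\cdot\nu'-b)-v(\zeta).
\]
Fix a large $N$. For small $\eps$ we have $Y_\varrho(y'+\eps^2\zeta/\kappa_0)\ge\zeta\cdot\nu'-b$ for $\zeta\in B_{N^2}$. In this ball, therefore,
\[
Lv\ge-\sum_jc_j\chi_{\{\zeta\cdot\nu'-b<a_j\}},\qquad v\ge k\sqrt{(\zeta\cdot\nu'-b-\bar a)^+}.
\]
By Lemma~\ref{lem:profile}, we deduce that $Lw\le0$ in $B_{N^2}\cap\{\zeta\cdot\nu'>b\}$ and that $w\le C$ in $B_{N^2}$, with $C$ independent of $N$. Since $v\ge0$, we also have $w\le0$ on $\{\zeta\cdot\nu'\le b\}$ and $w\le C(1+|\zeta|)^{1/2}$ everywhere. So a fixed multiple of $\zeta\mapsto w(b\nu'+N(\zeta-\nu'))$ satisfies the assumptions of Lemma~\ref{lem:boundary} on $B_2\cap\{\zeta\cdot\nu'>1\}$. We conclude that $w(Y\nu')\le C/\sqrt N$ for $Y\in[b,\bar a]$. For $Y=Y_\varrho(x)$ this reads
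\[
\bar u(x)/\eps\ge V(a_j-2b)-C/\sqrt N ,
\]
and the right-hand side exceeds $y_j$ if $N$ is large enough.
\end{proof}

\subsection{The limit crack}\label{sec:limit}

For every $\mu>0$, choose a family $u^\eps$ with load factor $\mu$. In analogy with \cite{Riva}, we introduce an artificial limit crack, for the moment unrelated to any opening. We let $A^\mu_*(t)$ be the union of the open balls $U$ such that
\begin{equation}\label{eq:Astar}
U\subseteq A^\eps(s)\quad\text{for some $s<t$ and all small }\eps .
\end{equation}
This set is open and contains $A_0$. It is bounded by Proposition~\ref{prop:upper}, and $A^\mu_*(t)=\bigcup_{s<t}A^\mu_*(s)$. By the monotonicity of the $\eps$-cracks, every compact subset of $A^\mu_*(t)$ also satisfies \eqref{eq:Astar}.

\begin{prop}\label{prop:least}
The map $A_\lambda(t):=\bigcup_{\mu<\lambda}A^\mu_*(t)$ is the least $\lambda$-stable evolution. It satisfies
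\begin{equation}\label{eq:leftcont}
A_\lambda(t)=\bigcup_{s<t}A_\lambda(s)=\bigcup_{\mu<\lambda}A_\mu(t),
\end{equation}
and statement \textup{(b)} of Theorem~\ref{thm:main} holds.
\end{prop}

\begin{proof}
We first show that $A^\lambda_*$ is $\lambda$-stable. Suppose that \eqref{eq:stable} fails for $A^\lambda_*(t_0)$ at a contact pair $(y,\nu)$, and let $H$ and $\tau$ be given by Proposition~\ref{prop:lower}. Then $H\subseteq A^\eps(s)$ for some $s\in(t_0-\tau,t_0)$ and all small $\eps$. So $B_\tau(y)\subseteq A^\eps(t)$ for $t\in(s,t_0)$ and small $\eps$. This means that $y\in A^\lambda_*(t_0)$, a contradiction.

Next, let $B(\cdot)$ be a $\lambda$-stable evolution and let $\mu<\lambda$. If a ball $U$ satisfies \eqref{eq:Astar}, then $\Xi(U)\subseteq B(t)$ for small $\eps$, by \eqref{eq:upper}. Each point of $U$ belongs to $\Xi(U)$ for small $\eps$, so
\begin{equation}\label{eq:incl}
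A^\mu_*(t)\subseteq B(t).
\end{equation}
Consequently $A_\lambda$ is contained in every $\lambda$-stable evolution, and in particular it is bounded. Taking $B=A^\lambda_*$ in \eqref{eq:incl}, we also see that $A^\mu_*$ is nondecreasing in $\mu$. Hence a compact subset of $A_\lambda(t_0)$ lies in $A^\mu_*(t_0)$ for all $\mu<\lambda$ close to $\lambda$. The first argument, applied with such a $\mu$, shows that $A_\lambda$ is $\lambda$-stable.

Being the least $\lambda$-stable evolution, $A_\lambda$ does not depend on the chosen families. The first equality in \eqref{eq:leftcont} is inherited from the sets $A^\mu_*$, and the second one follows from the definition of $A_\lambda$. Finally, for any family with load factor $\lambda$ we have $A_\lambda\subseteq A^\lambda_*$ by minimality. This is the first part of (b). The second part follows from \eqref{eq:upper} with $B=A_\mu$.
\end{proof}

\subsection{Asymptotic analysis}\label{sec:asymptotic}

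The quantity
\[
N(t,\mu):=|A_\mu(t)|+\int_{\R^d}\hh_{A_\mu(t),1}\d x
\]
is nondecreasing in both variables. We define $\mc N$ as the set of those $\lambda$ at which the monotone function $\mu\mapsto\int_0^TN(t,\mu)\d t$ is not right-continuous. This set is at most countable. The next proposition links the limit crack to the limit opening.

\begin{prop}\label{prop:conv}
Statement \textup{(c)} of Theorem~\ref{thm:main} holds.
\end{prop}

\begin{proof}
Let $\lambda\notin\mc N$. Then $N(t,\lambda^+)=N(t,\lambda)$ for a.e. $t$. By monotonicity, the same equality holds at every continuity point $t<T$ of $N(\cdot,\lambda)$, hence for all but countably many $t$. Fix such a time. As $\mu\downarrow\lambda$ we have $|A_\mu(t)\setminus A_\lambda(t)|\to0$, so (b) gives $\chi_{A^\eps(t)}\to\chi_{A_\lambda(t)}$ in $L^1(\R^d)$.

The cohesive energy is at least $\int_{A^\eps(t)\setminus A_0}\kappa$. By Proposition~\ref{prop:upper}, for $\mu>\lambda$, $\delta\in(0,1)$ and small $\eps$, it is at most
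\[
\int_{\Xi^{-1}(A_\mu(t))\setminus A_0}\kappa\d x+C\psi(\delta).
\]
Letting $\eps\to0$, and then $\delta\to0$ and $\mu\downarrow\lambda$, we obtain its convergence.

We turn to the openings. By linearity and monotonicity,
\[
0\le\hh_{A_\mu(t),p(t)}-\hh_{A_\lambda(t),p(t)}\le\|p\|_\infty\big(\hh_{A_\mu(t),1}-\hh_{A_\lambda(t),1}\big).
\]
Thus $\hh_{A_\mu(t),\mu p(t)}\to u(t)$ in $L^1(\R^d)$ as $\mu\downarrow\lambda$, and the convergence is uniform by \eqref{eq:holder}. So Proposition~\ref{prop:upper} gives $u^\eps(t)\le u(t)+o(1)$ uniformly.

Conversely, let $D\Subset A_\lambda(t)$ be smooth and let $\theta<1$. For some $s<t$ and all small $\eps$, we have $\xi^\eps=0$ and $p\ge\theta p(t)$ on $(s,t)\times D$. Applying \ref{M2} to $\theta\hh_{D,\lambda p(t)}-u^\eps$, we get $u^\eps(t)\ge\theta\hh_{D,\lambda p(t)}-o(1)$. By Dini's theorem, $\theta\hh_{D,\lambda p(t)}\to u(t)$ uniformly as $D\uparrow A_\lambda(t)$ and $\theta\uparrow1$. Hence $u^\eps(t)\to u(t)$ uniformly.

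By dominated convergence, $u^\eps\to u$ in $L^2((0,T)\times\R^d)$ and in $L^1((0,T)\times\R^d)$. Testing (EQ)$^\eps$ with $u^\eps$ yields
\[
\limsup_{\eps\to0}\int_0^T[u^\eps]^2\d t\le\lambda\int_0^T\!\!\int_{\R^d}p\,u\d x\d t=\int_0^T[u]^2\d t ,
\]
which gives the strong convergence in $L^2(0,T;H^{1/2}(\R^d))$.

Finally, assume that $p$ is strictly increasing in time. Let $\lambda>0$, let $h\in(0,T)$, and let $B_R$ be a $(\lambda+1)$-stable evolution. For $\mu>\lambda$ close to $\lambda$ we have $\mu p(t)\le\lambda p(t+h)$ on $B_R$, for all $t\le T-h$. So the map equal to $A_\lambda(t+h)$ for $t\le T-h$, and to $B_R$ afterwards, is a $\mu$-stable evolution. By the minimality of $A_\mu$, we get $\int_0^TN(t,\mu)\d t\le\int_0^TN(t,\lambda)\d t+Ch$. Since $h$ is arbitrary, $\lambda\notin\mc N$.
\end{proof}

\begin{cor}
For every $\lambda>0$, the evolution $A_\lambda$ satisfies \textup{(EI)}.
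\end{cor}

\begin{proof}
Let $\lambda\notin\mc N$. By Proposition~\ref{prop:conv}, along a subsequence we have
\[
\mc F^\eps(t)\to\mc E(t,A_\lambda(t))+\int_{A_\lambda(t)\setminus A_0}\kappa\d x\qquad\text{for a.e. }t .
\]
Dropping the viscous term in \eqref{eq:EBeps}, we obtain (EI) for a.e. $s<t$. All the terms in (EI) are left-continuous in $s$ and $t$ by \eqref{eq:leftcont}, so it holds for all $s<t$. If $\lambda\in\mc N$, we write (EI) for $\mu\notin\mc N$ and let $\mu\uparrow\lambda$, using \eqref{eq:leftcont} and dominated convergence.
\end{proof}

It remains to prove the opposite inequality. It is a consequence of stability alone, and it completes the proof of Theorem~\ref{thm:main}.

\begin{prop}
Let $B(\cdot)$ be a $\lambda$-stable evolution, and set $u(t)=\hh_{B(t),\lambda p(t)}$. If $t\mapsto\dist(x,B(t)^c)$ is continuous on $[t_1,t_2]\subseteq(0,T]$ for every $x$, then
\begin{equation}\label{eq:reverse}
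\mc E(t_1,B(t_1))\le\mc E(t_2,B(t_2))+\int_{B(t_2)\setminus B(t_1)}\kappa\d x+\lambda\int_{t_1}^{t_2}\!\!\int_{\R^d}\dot p\,u\d x\d t .
\end{equation}
\end{prop}

\begin{proof}
Fix $\theta\in(0,1)$ and a corresponding $\delta$, as in Section~\ref{sec:barriers}. The pairs $(B(t),\lambda p(t))$ are admissible with common constants $R,Q$. Let $E_t,\Gamma_t,\Theta_t$ be given by \eqref{eq:barrier}. For fixed $\eps$, the map $t\mapsto\Gamma_t$ is nondecreasing. It is also continuous on $[t_1,t_2]$ in the uniform norm, because the distance functions are equi-Lipschitz and supported in $\overline{B_R}$. We freeze the cohesive force along the barrier, setting $\vartheta_t=\frac\kappa\eps\sigma(\Gamma_t/\eps)$, and we consider the convex problem
\[
J(t):=\min_{v\in H^{1/2}_0(B_{R+2})}\Big\{\frac12[v]^2-\theta\lambda\int p(t)v\d x+\int\vartheta_tv^+\d x\Big\}.
\]
Its minimizer $v_t$ is nonnegative, and by uniform convexity it depends continuously on $t$ in $L^2$. In $B_{R+2}$ it solves $Lv_t+\xi=\theta\lambda p(t)$, where $0\le\xi\le\vartheta_t$ and $\xi=\vartheta_t$ on $\{v_t>0\}$. In particular $v_t$ is continuous on $\R^d$.

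\emph{Step 1: $v_t\le\Theta_t$ for small $\eps$, uniformly in $t$.} Let $m_0=\max(v_t-\Gamma_t)^+$ and $w=v_t-m_0\le\Gamma_t$. Then $w\le\eps\delta$ outside $E_t$, and $Lw\le\theta\lambda p(t)$ in $E_t$. By \ref{M1}, $w\le\eps+\theta\hh_{E_t,\lambda p(t)}$, so $w\le\Theta_t$. If $m_0>0$, there is a point $z$ where $w(z)=\Gamma_t(z)=\Theta_t(z)$ and $v_t(z)>0$. Near $z$ we have $Lw=\theta\lambda p(t)-\vartheta_t$. Then \ref{M3} contradicts \eqref{eq:strict} for small $\eps$. Hence $m_0=0$.

\emph{Step 2: the chain rule.} Let $t<t'$. Using $v_{t'}$ as a competitor for $J(t)$, and recalling that $\vartheta_t\ge\vartheta_{t'}$ and $v_{t'}\le\Gamma_{t'}$, we get
\begin{equation}\label{eq:chain}
J(t)\le J(t')+\theta\lambda\int(p(t')-p(t))v_{t'}\d x+\int(\vartheta_t-\vartheta_{t'})\Gamma_{t'}\d x .
\end{equation}
The function $\psi_*(y):=\psi(y)-y\sigma(y)$ is nondecreasing, takes values in $[0,1]$ and equals $1$ for $y\ge1$. For $a\le b$ one has
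\[
\begin{aligned}
(\sigma(a)-\sigma(b))\,b&=\psi_*(b)-\psi_*(a)+\int_a^b(\sigma(a)-\sigma(s))\d s\\
&\le\psi_*(b)-\psi_*(a)+(b-a)(\sigma(a)-\sigma(b)).
\end{aligned}
\]
We use this with $a=\Gamma_t/\eps$ and $b=\Gamma_{t'}/\eps$, and we sum \eqref{eq:chain} over a partition of $[t_1,t_2]$. The sum of the last terms above is at most $\sigma(0)$ times the largest increment of $\Gamma/\eps$, and it vanishes outside $B_{R+1}$. So it disappears as the partition is refined, and we obtain
\begin{equation}\label{eq:J}
J(t_1)\le J(t_2)+\theta\lambda\int_{t_1}^{t_2}\!\!\int\dot p\,v_t\d x\d t+\int\kappa\Big(\psi_*\Big(\frac{\Gamma_{t_2}}\eps\Big)-\psi_*\Big(\frac{\Gamma_{t_1}}\eps\Big)\Big)\d x .
\end{equation}

\emph{Step 3: the limit $\eps\to0$.} Let $D\Subset B(t)$ be open. For small $\eps$ we have $\Gamma_t\ge\eps$ on $D$, hence $\vartheta_t=0$ there. By \ref{M1}, Step 1 and \eqref{eq:hE},
\[
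\theta\hh_{D,\lambda p(t)}\le v_t\le2\eps+\theta(1+C\sqrt\eps)\,u(t)\circ\Xi .
\]
Thus $v_t\to\theta u(t)$ pointwise, with a uniform bound. Moreover
\[
-\frac{\theta\lambda}2\int p(t)v_t\d x\le-\frac12[v_t]^2=J(t)\le\theta^2\mc E(t,D),
\]
where the last inequality uses the competitor $\theta\hh_{D,\lambda p(t)}$. Letting $\eps\to0$ and $D\uparrow B(t)$, we find $J(t)\to\theta^2\mc E(t,B(t))$.

The last integrand in \eqref{eq:J} is at most $\kappa$. It vanishes outside $\Xi^{-1}(B(t_2))$ and, for small $\eps$, on any given compact subset of $B(t_1)$. Therefore
\[
\theta^2\mc E(t_1,B(t_1))\le\theta^2\mc E(t_2,B(t_2))+\theta^2\lambda\int_{t_1}^{t_2}\!\!\int\dot p\,u\d x\d t+\int_{B(t_2)\setminus B(t_1)}\kappa\d x ,
\]
and \eqref{eq:reverse} follows as $\theta\uparrow1$.
\end{proof}

\appendix
\section{Existence of viscous cohesive evolutions}\label{app}

\begin{thm}
Assume \eqref{eq:data}, \ref{s1} and \ref{s2}. For all $\eps,\eta,\lambda>0$ there exists a viscous cohesive evolution.
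\end{thm}

\begin{proof}
For $n\ge1$, $y\in\R$ and $z\ge0$, let $\sigma_n(y,z)=\sigma(z)\min\{1,y^+/\max\{z,1/n\}\}$. This function is bounded and Lipschitz, and it vanishes for $y\le0$. Set
\[
\xi_n[u](t)=\chi_{A_0^c}\,\frac\kappa\eps\,\sigma_n\Big(\frac{u(t)}\eps,\frac{\max_{s\le t}u(s)^+}\eps\Big).
\]
The equation
\begin{equation}\label{eq:mild}
u(t)=\frac1\eta\int_0^tP_{(t-s)/\eta}*\big(\lambda p(s)-\xi_n[u](s)\big)\d s
\end{equation}
has a solution $u_n\in C([0,T];C_0(\R^d))\cap L^\infty(0,T;L^1(\R^d))$. This follows from the contraction principle in an exponentially weighted supremum norm, since $0\le\xi_n[u]\le C_n|u|$ and the $L^1$ bound is preserved by the iteration. The source term belongs to $L^2$, so $u_n\in H^1(0,T;L^2)\cap L^2(0,T;H^1)$ solves $\eta\dot u_n+Lu_n+\xi_n=\lambda p$, where $\xi_n=\xi_n[u_n]$. Testing with the negative part of $u_n$ shows that $u_n\ge0$.

Integrating \eqref{eq:mild} in space gives $\int_0^T\!\int\xi_n\le\lambda\int_0^T\!\int p$. Thus $\xi_n$ is bounded in $L^1\cap L^\infty$, and $u_n$ is bounded in $H^1(0,T;L^2)\cap L^2(0,T;H^1)$. By \eqref{eq:mild}, the functions $u_n$ are equicontinuous, and they lie below the solution with no cohesive force, which belongs to $C([0,T];C_0(\R^d))$. Up to a subsequence, $u_n\to u$ uniformly and $\xi_n\rightharpoonup\xi$ weakly in $L^2$. The history variables converge uniformly as well, and (ID)$^\eps$ and (EQ)$^\eps$ hold. The bounds in (CL)$^\eps$ pass to the limit. On $\{\gamma>0\}$, the forces $\xi_n$ converge pointwise to $\chi_{A_0^c}\frac\kappa\eps\sigma(\frac\gamma\eps)\frac u\gamma$, which completes the proof of (CL)$^\eps$.
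\end{proof}

\end{document}
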